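\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\GG{{\cal G}}
\def\MM{{\cal M}}
\def\EE{{\cal E}}
\def\OO{{\cal O}}
\def\DD{{\cal D}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\lr{\leftrightarrow}

\title{\Large\bf Continuity of the Phase Transition for\\ Long-range Potts Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $q$-state Potts chain with couplings decaying like $|x|^{-1-\alpha}$, $q\ge3$, is known to have a discontinuous transition when $\alpha$ is small and when $\alpha=1$. Renormalization group arguments and simulations predict a continuous transition for some values of $\alpha$ in between.

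In this paper we prove that such a regime exists for every $q\ge3$. If $\alpha<1$ is close to $1$ and the nearest-neighbor coupling is large, then the magnetization vanishes at the critical point and the critical Gibbs measure is unique. We also determine two critical exponents. The critical two-point function is comparable to $|x|^{\alpha-1}$, and the critical magnetization in a small field $t$ is comparable to $t^{(1-\alpha)/(1+\alpha)}$.
\end{abstract}

\section{Introduction}

Suppose that $q\ge3$ is an integer and that $J$ is a non-negative, even, summable function on $\Z\setminus\{0\}$. The $q$-state Potts chain gives each $x\in\Z$ a color $\sigma_x\in\{1,\dots,q\}$, with formal weight
$$
\exp\Big(\beta\sum_{x<x'}J(x-x')1_{\{\sigma_x=\sigma_{x'}\}}\Big).
$$
Let ${\mathbb P}^1_\beta$ be the Gibbs measure with boundary color $1$. The magnetization and the critical point are
$$
m(\beta):=\frac{q\,{\mathbb P}^1_\beta(\sigma_0=1)-1}{q-1},\qquad \beta_c:=\inf\{\beta:m(\beta)>0\}.
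$$
The phase transition is said to be continuous if $m(\beta_c)=0$.

When $J(x)$ is comparable to $|x|^{-1-\alpha}$, there is a phase transition exactly for $0<\alpha\le1$ (see \cite{Dy,FS,ACCN}). For $\alpha<1$ it is continuous in the analogous percolation and Ising models \cite{Be,ADS}. For $q\ge3$ the known results point the other way. At $\alpha=1$ the transition is discontinuous \cite{ACCN} (see also \cite{DGT}, and \cite{Bh} for the size of the jump in the Ising case). For small $\alpha$ a first-order transition was established by Biskup, Chayes and Crawford \cite{BCC}. On the square lattice the nearest-neighbor transition is continuous for $q\le4$ and discontinuous for $q>4$ \cite{DST,DGHMT}, but those proofs rely on planarity.

The kink renormalization of Anderson, Yuval and Hamann \cite{AYH} was extended to $\alpha<1$ by Kosterlitz \cite{Ko} and to Potts spins by Cardy \cite{Ca}. It predicts a critical fixed point for every $q$ when $\alpha$ is slightly less than $1$. The boundary between the first-order and the continuous regime has since been studied numerically (see, for instance, \cite{GU,BDD,RD}). As far as we know, continuity has not been proved for any $q\ge3$ and any $\alpha$.

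In this paper we prove it for every $q\ge3$. We take $J(x)=|x|^{-1-\alpha}$ for $|x|\ge2$, and we assume that $1-\alpha>0$ is small and $J(1)$ is large, both in terms of $q$ only. We show that $m(\beta_c)=0$, and that the two-point function $G$ and the magnetization $m(\beta_c,t)$ in a field $t$ satisfy
$$
G(x)\asymp|x|^{\alpha-1}\quad(x\ne0),\qquad m(\beta_c,t)\asymp t^{(1-\alpha)/(1+\alpha)}\quad(0<t\le1).
$$
The first estimate is the exponent $\eta=2-\alpha$ of Fisher, Ma and Nickel \cite{FMN}, and the second is the corresponding hyperscaling exponent. For percolation, estimates of this kind are due to Hutchcroft \cite{H2,H3}. We do not locate the boundary between the two regimes, and the case $J(1)=1$ is not covered.

The proof makes the flow equations of \cite{AYH,Ko,Ca} rigorous. We write the interaction as a Gaussian field with a finite range decomposition of the type in \cite{HS}, and we integrate out one scale at a time. Polymer activities, large field norms and the extraction of local terms go back to Brydges and Yau \cite{BY}; see \cite{Br} for an exposition and \cite{Fa,Sl} for the Coulomb gas and long-range $O(n)$ models. We select a bounded orbit by a topological argument in the spirit of Bleher and Sinai \cite{BS}, and then identify its temperature as the critical one by the sharpness theorem of \cite{H1}. All renormalization estimates are proved here.

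Section 2 collects facts about Potts chains and rewrites the partition function as a gas of defects. In Section 3 we renormalize this gas, prove continuity (Theorem \ref{t:main}) and derive the two exponents. Section 4 gives examples in which the order of the transition changes.

We will choose large constants $L$ and $A$, in this order. The letter $c$ denotes positive constants depending only on $q$, and $C$ denotes positive constants that may also depend on $L$ and $A$. Their values may change from line to line. We write $O(r)$ for a quantity bounded by $Cr$. None of these constants depends on $\alpha$, $\beta$, $J(1)$ or the scale. The constants $c_1,c_2,\dots$ and those in $\asymp$ may depend on the model.

\section{Long-range Potts Chains}

The following assumptions are in force in Sections 2 and 3.
\begin{description}
\item{(A1)} $J(x)=|x|^{-1-\alpha}+H1_{\{|x|=1\}}$ for $x\ne0$.
\item{(A2)} $H\ge H_0$ and $0<\eps:=1-\alpha\le\eps_0$.
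\end{description}
The constants $H_0$ and $\eps_0\le1/2$ depend only on $q$. They are fixed in the proof of Proposition \ref{p:orbit}.

Let $e_1,\dots,e_q$ be the standard basis of $\R^q$. Put $v_a:=e_a-q^{-1}(1,\dots,1)$ and $v:=v_1$, and let $V$ be the span of the $v_a$. Then $v_a\cdot v_b=1_{\{a=b\}}-1/q$. Permutations of the colors act on $V$. We write $s_x:=v_{\sigma_x}$.

Fix a non-zero, non-negative, positive definite, even function $u\in C_c^\infty(-1,1)$, and let $u_\alpha:=u/\int_0^1r^\alpha u(r)dr$. For an integer $L\ge48$ define
$$
\Gamma_j(x):=\int_1^{L^j}r^{-2-\alpha}u_\alpha(x/r)\,dr,\qquad\Gamma:=\Gamma_\infty .
$$
These functions and their differences $\Gamma-\Gamma_j$ are non-negative and positive definite. The function $\Gamma_1$ is supported in $(-L,L)$, and
\begin{equation}\label{e:dec}
\Gamma(x)=|x|^{-1-\alpha}\quad(|x|\ge1),\qquad\Gamma(x)=\Gamma_1(x)+L^{-1-\alpha}\Gamma(x/L).
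\end{equation}
For $k\le2$, the $k$-th derivatives of $\Gamma$ and $\Gamma_1$ are bounded by $c(1+|x|)^{-1-\alpha-k}$. On a circle, every kernel is replaced by its periodization.

For $f:\Z/N\Z\to V$ and $0\le j\le\infty$, let
$$
Q^{(j)}_N(f):=\sum_\sigma\exp\Big(-\beta H\sum_x1_{\{\sigma_{x-1}\ne\sigma_x\}}+\frac\beta2\sum_{x,x'}\Gamma_j(x-x')s_x\cdot s_{x'}+\sum_xf(x)\cdot s_x\Big).
$$
We omit the superscript when $j=\infty$. Up to a factor independent of $f$, $Q_N(f)$ is the periodic partition function of our chain in the field $f$. The pressure
$$
p(t):=\lim_{N\to\infty}\frac1N\log\frac{Q_N(tv)}{Q_N(0)}
$$
exists and is convex. For $t>0$ we put $m(\beta,t):=p'(t+)/|v|^2$.

We will use the following known facts.
\begin{description}
\item{(P1)} The spin measure of $Q^{(j)}_N(0)$ is obtained by coloring the clusters of a random-cluster measure $\phi^{(j)}_N$ independently and uniformly. This measure satisfies the FKG inequality and is stochastically increasing in $j$ (see \cite{Gr}).
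\item{(P2)} Let $\phi^{\rm w}$ be the wired random-cluster measure on $\Z$ and $G(x):=\phi^{\rm w}(0\lr x)$. Then $m(\beta)=\phi^{\rm w}(0\lr\infty)$. This function is non-decreasing and right continuous, and $|v|^2m(\beta)\le p'(0+)$. If $m(\beta)=0$, then the Gibbs measure is unique, $\phi_N(0\lr x)\to G(x)$ as $N\to\infty$, and $G(x)\to0$ as $|x|\to\infty$ (see \cite{ACCN,Gr}).
\item{(P3)} If $\beta<\beta_c$, then the size of the cluster of $0$ has an exponential tail under $\phi^{\rm w}$. In particular $\sum_xG(x)<\infty$ (Theorem 1.5 in \cite{H1}).
\item{(P4)} For even $N$ the periodic model is reflection positive through sites and through bonds. For $k\in(2\pi/N)\Z$ with $0<|k|\le\pi$ it satisfies the infrared bound (see \cite{FILS,BCC})
$$
\sum_x\phi_N(0\lr x)e^{ikx}\le c\Big(\beta\sum_{x\ne0}J(x)(1-\cos kx)\Big)^{-1}.
$$
\end{description}

We now pass to rescaled variables. A \emph{block} is an interval $[x,x+1)$ with $x\in\Z$, either on $\R$ or on the circle $\T_n:=\R/n\Z$. We always take $n\ge10$. Let $\mu_j$ give mass $L^{-j}$ to each point of $L^{-j}\Z$. For $V$-valued functions put
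$$
\la h,s\ra_j:=\int h\cdot s\,d\mu_j,\qquad(\Gamma*_js)(x):=\int\Gamma(x-x')s(x')\mu_j(dx'),
$$
$$
|h|_Y^2:=\int_Y(|h|^2+|h'|^2)\,dx .
$$
Fields $h$ may take values in the complexification of $V$. On a block $B$ we have $\sup_B|h|\le2|h|_B$.

A Gaussian field with covariance $g\Gamma$ has independent centered components in an orthonormal basis of $V$, each with this covariance. Let $\xi$ have covariance $g\Gamma$ or $g\Gamma_1$ with $g\le2$, and let $Y$ be a finite union of blocks. The covariance operator of $(\xi,\xi')$ on $L^2(Y)$ has norm at most $c$ and trace at most $c|Y|$. We can therefore fix $\kappa\in(0,1)$, depending only on $q$, such that
\begin{equation}\label{e:gauss}
\E\,e^{4\kappa|\xi|_Y^2}\le2^{|Y|}.
\end{equation}
If $|s|\le2$, then
\begin{equation}\label{e:young}
\big|e^{\la h,1_Ys\ra_j}\big|\le c^{|Y|}e^{\kappa|h|_Y^2/4},\qquad|\Gamma*_js|_Y^2+|\Gamma_1*_js|_Y^2\le c|Y|.
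\end{equation}

\begin{defn}
A \emph{defect} is a triple $\gamma=(X,a,b)$, where $X=[x,x+k)$ is a union of $k\ge1$ blocks and $a,b$ are colors. We put $X^+:=[x-1,x+k+1]$, and call $\gamma$ \emph{neutral} if $a=b$. On $\T_n$ we allow arcs with $k\le n-3$ and one \emph{extra defect} $(\T_n,1,1)$, for which $X^+:=\T_n$.

A \emph{configuration} $\GG$ is a finite sequence of defects, cyclic on $\T_n$, in which consecutive defects are separated by at least three blocks and the second color of each is the first color of the next. Its \emph{profile} $s_\GG$ is the step function that changes from $v_a$ to $v_b$ at the left endpoint of each defect $(X,a,b)$. There are $q$ empty configurations, with the constant profiles $v_a$. The extra defect forms a configuration by itself, with profile $v$.
\end{defn}

An \emph{activity} $K$ assigns a function $K(\gamma,h)$ to each defect on $\R$ and to each extra defect. This function is a finite real linear combination of functions $\exp(\sum_iw_i\cdot h(x_i))$ with $x_i\in X^+$ and $w_i\in V$. In particular it is entire in $h$. On the defects on $\R$, we require $K$ to be invariant under integer translations and under permutations of colors, acting on $\gamma$ and $h$ together. Arcs inherit their activity from $\R$. Define
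$$
\|K\|:=\sup_{\gamma,h}A^{|X|}e^{-\kappa|h|^2_{X^+}}|K(\gamma,h)|,\qquad
Z_j(K;h):=\sum_{\GG\text{ on }\T_n}e^{\la h,s_\GG\ra_j}\prod_{\gamma\in\GG}K(\gamma,h).
$$
The activity $U_j$ of a single kink is zero except on
$$
U_j\big(([x,x+1),a,b),h\big):=\int_{[x,x+1)}e^{\la h,1_{[x,t)}(v_a-v_b)\ra_j}\mu_j(dt),\qquad a\ne b.
$$
It satisfies $\|U_j\|\le cA$.

Consider a finite family of objects, each occupying an interval of blocks. Fill every gap of at most two blocks in the union of these intervals. We call the resulting components \emph{hulls}, and the objects in one hull form a \emph{group}. Distinct hulls are at least three blocks apart. On $\T_n$ a hull is either an arc of length at most $n-3$ or the whole circle.

\begin{lemma}\label{l:count}
Suppose that each object $o$ has a length $k(o)$, a root block in its interval and a weight $\omega(o)\ge0$. Let $D\ge1$, and suppose that the sum of $\omega(o)(2D)^{k(o)+2}$ over the objects with any given root is at most $\Omega\le1/2$. Then for every $Y$ and $m\in\{2,3\}$,
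$$
D^{|Y|}\sum\prod_o\omega(o)\le c\,\Omega^m,
$$
where the sum is over the groups with hull $Y$ and at least $m$ objects. If a subclass of objects satisfies the hypothesis with $\Omega'$, then the sum over groups of two objects, at least one from the subclass, is at most $c\,\Omega\Omega'D^{-|Y|}$.
\end{lemma}

\begin{proof}
Since $|Y|\le\sum_o(k(o)+2)$, the left hand side is at most
$$
2^{-|Y|}\sum_{i\ge m}\frac{(|Y|\Omega)^i}{i!}\le2^{-|Y|}e^{|Y|/2}|Y|^m\Omega^m .
$$
In the second case the corresponding bound is $2^{-|Y|}|Y|^2\Omega\Omega'$.
\end{proof}

\begin{lemma}\label{l:init}
If $y_0:=e^{-\beta H}$ is small in terms of $A$, then there is an activity $K_0=y_0U_0+R_0$ with $\|R_0\|\le Cy_0^2$ such that $Q^{(0)}_N(h)=Z_0(K_0;h)$ on $\T_N$.
\end{lemma}

\begin{proof}
Take as objects the blocks $[x,x+1)$ with $\sigma_{x-1}\ne\sigma_x$, labeled by these two colors. Each group defines a defect $\gamma=(Y,a,b)$. Here $Y$ is its hull and $a,b$ are the colors on the two sides; we use the extra defect if $Y=\T_N$. Let $K_0(\gamma,h)$ be the sum of $y_0^m\exp\la h,1_Y(s-s_\gamma)\ra_0$ over the groups defining $\gamma$, where $m$ is the number of objects and $s$ is the spin configuration. The identity follows. Groups with one object give $y_0U_0$. The others are bounded by \eqref{e:young} and Lemma \ref{l:count} with $D=cA$.
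\end{proof}

\section{Continuity of the Phase Transition}

We first integrate out one scale exactly. Fix $j\ge0$, an activity $K$, and numbers $g\in(0,2]$ and $\nu,\delta\in[-1/2,1/2]$. Let $\zeta$ be Gaussian with covariance $g\Gamma_1$, and put
\begin{equation}\label{e:S}
Sh(x):=(1-\delta)L^{-1}h(x/L),\qquad g':=gL^\eps(1-\delta)^{-2}.
\end{equation}
By \eqref{e:dec}, if $\xi'$ is independent of $\zeta$ and has covariance $g'\Gamma$, then $\zeta+S\xi'$ has covariance $g\Gamma$. For a profile $s$ and a configuration $\GG$, define
\begin{align*}
\EE(s)&:=\frac12\iint\Gamma_1(x-x')1_{\{s(x)\ne s(x')\}}\mu_j(dx)\mu_j(dx')\ge0,\\
w(\GG,h)&:=e^{-g\EE(s_\GG)}\,\E\prod_{\gamma\in\GG}K(\gamma,Sh+\zeta+g\Gamma_1*_js_\GG),\\
I(B)&:=\exp\big(-\nu-\delta\la h,1_Bs_\GG(L\,\cdot)\ra_{j+1}\big)-1 .
\end{align*}

The \emph{closure} of $X=[x,x+k)$ is the interval $\bar X$ of $\lceil k/L\rceil$ blocks starting at $\lfloor x/L\rfloor$. The closure of $\T_{nL}$ is $\T_n$. One checks directly that $X^+\subset L\bar X^+$. Our objects are now the defects, which occupy their closures, and \emph{marked blocks} of the new scale. A group $(\GG,\MM)$ of defects and marked blocks defines a new defect $\gamma'=(Y,a,b)$ as in Lemma \ref{l:init}. Put
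\begin{equation}\label{e:K'}
K'(\gamma',h):=\sum_{(\GG,\MM)\text{ defining }\gamma'}e^{\la h,\,s_\GG(L\cdot)-s_{\gamma'}\ra_{j+1}}\,w(\GG,h)\prod_{B\in\MM}I(B).
\end{equation}
The sum is finite, and $s_\GG(L\,\cdot)-s_{\gamma'}$ is supported in $Y$.

\begin{lemma}\label{l:step}
$K'$ is an activity, and there is a number $E$ independent of $n$ and $h$ such that
$$
\E\,Z_j(K;Sh+\zeta)=e^{En}Z_{j+1}(K';h).
$$
Here the left hand side is on $\T_{nL}$ and the right hand side is on $\T_n$. The summand in \eqref{e:K'} has modulus at most
\begin{equation}\label{e:term}
c^{|Y|}e^{\kappa|h|^2_{Y^+}}\big(c|\nu|+c|\delta|\big)^{|\MM|}\prod_{(X,a,b)\in\GG}(c/A)^{|X|}\|K\|.
\end{equation}
\end{lemma}

\begin{proof}
Since $v_a\cdot v_b=|v|^2-1_{\{a\ne b\}}$, the quantity $\frac12\la s,\Gamma_1*_js\ra_j+\EE(s)$ is a constant multiple of $n$. So, by the Cameron--Martin formula, the left hand side equals $e^{E'n}\sum_\GG e^{\la Sh,s_\GG\ra_j}w(\GG,h)$ for some $E'$. Moreover,
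$$
e^{\la Sh,s_\GG\ra_j}=e^{(1-\delta)\la h,s_\GG(L\cdot)\ra_{j+1}}=e^{\nu n}e^{\la h,s_\GG(L\cdot)\ra_{j+1}}\prod_B(1+I(B)).
$$
Expand the product as a sum over sets $\MM$ of marked blocks, and split $(\GG,\MM)$ into groups.

The sets $LY^+$ belonging to different hulls are at distance at least $L$. Each contains the sets $X^+$ of its own defects, and hence their jump points. As $\Gamma_1$ has range less than $L$, the restrictions of $\zeta$ to these sets are independent. For the same reason $\EE$ is additive over the groups, and on $LY^+$ the shift $\Gamma_1*_js_\GG$ depends only on the group with hull $Y$. Thus $w$ factorizes over the groups. If $Y$ is an arc, its factor is the same as on $\R$. The profile $s_\GG(L\,\cdot)$ is the new profile plus the sum of the differences appearing in \eqref{e:K'}. Summing over the groups that define each new defect gives the identity. The properties of an activity are clearly preserved.

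For the bound, note that the sets $X^+$ in a configuration are disjoint, and that $|Sh|^2_{LY^+}\le4L^{-1}|h|^2_{Y^+}$. Use $|h_1+h_2+h_3|^2\le3\sum|h_i|^2$ together with \eqref{e:gauss} and \eqref{e:young}. Since $L\ge48$, this gives
$$
|w(\GG,h)|\le e^{\kappa|h|^2_{Y^+}/4}\prod(c/A)^{|X|}\|K\|.
$$
Also $|I(B)|\le c(|\nu|+|\delta|)e^{\kappa|h|_B^2/4}$. The remaining factor is bounded by \eqref{e:young}.
\end{proof}

A profile with one jump, located in $L^{-j}\Z$, has energy $\EE$ equal to
$$
\lambda_j:=\int_{(0,\infty)}x\Gamma_1(x)\mu_j(dx).
$$
This is a Riemann sum for
$$
\lambda:=\int_0^\infty x\Gamma_1(x)dx=\int_1^Lr^{-\alpha}dr\int_0^1ru_\alpha(r)dr .
$$
The total variation of $x\Gamma_1(x)$ is at most $c$, so $|\lambda_j-\lambda|\le cL^{-j}$. As $\eps\to0$, $\lambda$ tends to $\ell:=\log L$. We take $\eps_0$ so small, in terms of $L$, that $|\lambda-\ell|\le1/100$ and $L^\eps\le1.01$.

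\begin{lemma}\label{l:est}
There are $L,A,M$ and $y_*>0$, depending only on $q$, with the following property. Suppose that
\begin{equation}\label{e:dom}
0<g\le9/8,\qquad0<y\le y_*,\qquad K=yU_j+R,\qquad\|R\|\le My^2 .
\end{equation}
Then there are $\nu,\delta=O(y^2)$ for which $K'=y'U_{j+1}+R'$ with
$$
y'=Le^{-g\lambda_j}y\,(1+O(y)),\qquad\|R'\|\le My'^2 .
$$
\end{lemma}

\begin{proof}
Until the last paragraph we assume only that $\|R\|\le y$ and that $y$ is small. The constants then do not depend on $M$. Let $B_0:=[0,1)$ and $\gamma_{ab}:=(B_0,a,b)$, and put
$$
F_{ab}(f):=\E\,R(\gamma_{ab},f+\zeta+g\Gamma_1*_js_{\gamma_{ab}}).
$$
Write $r:=\|R\|/A$ and $|f|:=|f|_{[-1,2]}$. As in the previous proof, $|F_{ab}(f)|\le cre^{3\kappa|f|^2}$. By Cauchy's estimates, $\|DF_{ab}(0)\|\le cr$ and
\begin{equation}\label{e:taylor}
\begin{split}
|F_{ab}(f)-F_{ab}(0)|&\le cr|f|e^{3\kappa|f|^2},\\
|F_{ab}(f)-F_{ab}(0)-DF_{ab}(0)f|&\le cr|f|^2e^{3\kappa|f|^2}.
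\end{split}
\end{equation}
By symmetry, $F_{ab}(0)$ depends only on whether $a=b$. On constant fields $DF_{aa}(0)$ is invariant under the permutations fixing $a$, so it is a multiple of $f\mapsto v_a\cdot f$. Define $\nu$ and $\delta$ by
$$
\nu:=LF_{aa}(0),\qquad DF_{aa}(0)f=\delta\,v_a\cdot f\quad\text{for constant }f .
$$
Then $|\nu|\le cLr$ and $|\delta|\le cr$. For integers $0\le x<L$, the field $f_x:=(Sh)(x+\cdot)$ satisfies
\begin{equation}\label{e:fx}
|f_x|\le cL^{-1}|h|,\qquad|f_x-f_x(0)|\le cL^{-3/2}|h|,\qquad 3|f_x|^2\le|h|^2/4 .
\end{equation}

In \eqref{e:K'} we expand each factor $K$ as $yU_j+R$. We regard the two terms as different objects, called $U$-defects and $R$-defects. The bound \eqref{e:term} holds with the corresponding norms. There are five kinds of groups.

\medskip
(1) \emph{One $U$-defect.} If two profiles $s$ and $\tilde s$ agree outside a bounded set, a Gaussian computation gives
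\begin{equation}\label{e:undo}
e^{-g\EE(s)}\,\E\,e^{\la\zeta+g\Gamma_1*_js,\,\tilde s-s\ra_j}=e^{-g\EE(\tilde s)} .
\end{equation}
So, for $a\ne b$, these groups contribute to $K'(\gamma_{ab},h)$ the amount
$$
ye^{-g\lambda_j}\sum_{x=0}^{L-1}\int_{[x,x+1)}\exp\big\la h,(1_{[0,x/L)}+(1-\delta)1_{[x/L,t/L)})(v_a-v_b)\big\ra_{j+1}\,\mu_j(dt).
$$
This is $Le^{-g\lambda_j}yU_{j+1}$ plus an activity of norm $O(y|\delta|)$.

\medskip
(2) \emph{One non-neutral $R$-defect of length one.} The contribution is
$$
e^{-g\lambda_j}\sum_{x=0}^{L-1}e^{\la h,1_{[0,x/L)}(v_a-v_b)\ra_{j+1}}F_{ab}(f_x).
$$
Replace $F_{ab}(f_x)$ by $F_{ab}(0)$. Then replace $x/L$ by $t$ and average over $t\in[x/L,(x+1)/L)$ with respect to $\mu_{j+1}$. By \eqref{e:taylor} and \eqref{e:fx}, each replacement changes each of the $L$ terms by at most $cL^{-1}re^{\kappa|h|^2}$. So we obtain $Le^{-g\lambda_j}F_{12}(0)U_{j+1}$ plus an activity of norm at most $ce^{-g\lambda_j}\|R\|$.

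\medskip
(3) \emph{One neutral $R$-defect of length one, or one marked block.} The contribution to $K'(\gamma_{aa},h)$ is $\sum_{x=0}^{L-1}F_{aa}(f_x)+I(B_0)$. By \eqref{e:taylor} and \eqref{e:fx}, the sum differs from
$$
\nu+\delta(1-\delta)L^{-1}\sum_{x=0}^{L-1}v_a\cdot h(x/L)
$$
by at most $cL^{-1/2}re^{\kappa|h|^2}$. The average $L^{-1}\sum_xh(x/L)$ is within $L^{-1/2}|h|$ of $\int_{B_0}h\,d\mu_{j+1}$. On the other hand, in norm,
\begin{equation}\label{e:I}
I(B_0)=-\nu-\delta\la h,1_{B_0}v_a\ra_{j+1}+O(\nu^2+\delta^2).
\end{equation}
The leading terms cancel. What is left has norm at most $cL^{-1/2}\|R\|+Cy^2$.

\medskip
(4) \emph{One defect of length $k\ge2$.} Here $|Y|\le k/2$. Indeed, $\lceil k/L\rceil\le k/2$. If the hull is all of $\T_n$, then $10\le n\le\lceil k/L\rceil+2$, which again gives $n\le k/2$. At most $q^2L|Y|$ defects of length $k$ have hull $Y$. By \eqref{e:term}, the norm of this contribution is at most
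$$
q^2L\sum_{k\ge2}k\,(cA)^{k/2}(c/A)^k\|R\|\le L^{-1}\|R\|,
$$
provided $A$ is large in terms of $L$.

\medskip
(5) \emph{At least two objects.} Apply Lemma \ref{l:count} with $D=cA$ and the weights in \eqref{e:term}. The root of an object is the first block it occupies. As in (4), the series $\sum_k(c/A)^k(2D)^{\lceil k/L\rceil+2}$ converges. Hence we may take $\Omega=Cy$, and $\Omega'=C\|R\|$ for the subclass of $R$-defects and marked blocks. These groups therefore have total norm $O(y^2)$. We also record that
\begin{equation}\label{e:third}
\text{without the groups of exactly two $U$-defects, the norm is }O(y^3+y\|R\|).
\end{equation}

\medskip
Put $y':=Le^{-g\lambda_j}(y+F_{12}(0))$. We have shown that
$$
\|R'\|\le c(L^{-1/2}+e^{-g\lambda_j})\|R\|+Cy^2 .
$$
Now assume \eqref{e:dom}, with $y_*$ small in terms of $M$. Then $|F_{12}(0)|\le cMy^2\le y/2$. Since $e^{g\lambda_j}\le cL^{9/8}$,
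$$
\frac{\|R'\|}{y'^2}\le cL^{-2}\big(L^{-1/2}e^{2g\lambda_j}+e^{g\lambda_j}\big)M+C\le cL^{-1/4}M+C .
$$
Choose $L$ so that $cL^{-1/4}\le1/2$, then $A$, and then $M\ge2C$. We also take $M$ larger than the constant in Lemma \ref{l:init}.
\end{proof}

The constants $L$, $A$ and $M$ are now fixed, while $y_*$ may still be decreased. The number $\delta$ is of order $y^2$, but we do not know its sign. We next find a correction of $g$ whose increment has a definite sign. Let $\xi$ be Gaussian on $\R$ with covariance $g\Gamma$, and define
$$
P_j(K,g):=\frac1{|v|^2}\frac d{dt}\Big|_{t=0}\sum_{k\ge1}\E\,K\big(([0,k),1,1),\,tv+\xi+g\Gamma*_jv\big).
$$
This is linear in $K$ and vanishes on $U_j$. For complex $|t|\le1$ the $k$-th term is at most $(c/A)^k\|K\|$. Hence $|P_j(K,g)|\le c\|K\|$.

\begin{lemma}\label{l:sign}
Under \eqref{e:dom}, with $y_*$ small enough,
$$
P_{j+1}(K',g')=P_j(K,g)-\delta-a'y^2\qquad\text{for some }a'\in[C^{-1},C].
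$$
\end{lemma}

\begin{proof}
We insert $h=tv+\xi'+g'\Gamma*_{j+1}v$ into \eqref{e:K'} and consider the groups in turn.

A single neutral defect $\gamma$ of color $1$ and any length contributes $\E\,R(\gamma,Sh+\zeta+g\Gamma_1*_jv)$. By \eqref{e:dec} and \eqref{e:S}, the argument of $R$ is
$$
(1-\delta)L^{-1}tv+(\zeta+S\xi')+g\Gamma*_jv+\frac\delta{1-\delta}\,g(\Gamma-\Gamma_1)*_jv .
$$
The field $\zeta+S\xi'$ has the law of $\xi$. The last term changes the derivative in $t$ by $O(|\delta|\|R\|)$ in total, as one sees by applying Cauchy's estimate to its coefficient. There are $L$ left endpoints over the block $B_0$, and this cancels the factor $L^{-1}$. So these groups contribute $P_j(K,g)+O(y^4)$.

By \eqref{e:I}, a single marked block contributes $-\delta+O(y^4)$.

By \eqref{e:third}, up to $O(y^3)$ it remains to treat the groups of two $U$-defects $([x_1,x_1+1),1,b)$ and $([x_2,x_2+1),b,1)$. Here $b\ne1$, $0\le x_1<L$ and $x_1+4\le x_2<4L$. Let $t_i\in[x_i,x_i+1)$ be the integration variables in $U_j$. Let $\tilde s$ equal $v_b$ on $[t_1,t_2)$ and $v$ elsewhere. By \eqref{e:undo}, the group contributes
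$$
y^2\iint e^{-g\EE(\tilde s)}e^{\la h,\psi\ra_{j+1}}\mu_j(dt_1)\mu_j(dt_2),
$$
where $\psi:=\big((1-\delta)1_{[t_1/L,t_2/L)}+\delta1_{[x_1/L,x_2/L)}\big)(v_b-v)$. At $t=0$ the expectation of the integrand lies in $[C^{-1},C]$. Differentiation in $t$ multiplies it by
$$
\la v,\psi\ra_{j+1}=-L^{-1}\big((1-\delta)(t_2-t_1)+\delta(x_2-x_1)\big)\in[-C,-L^{-1}].
$$
There is at least one such group, and there are at most $C$ of them. Their total therefore lies in $[-Cy^2,-C^{-1}y^2]$, and it absorbs the error $O(y^3)$.
\end{proof}

The next lemma describes a dilute gas when the field is localized. Let $\chi(x):=\min(x,1-x)$ on $[0,1]$ and $\chi:=0$ elsewhere on $\T_n$.

\begin{lemma}\label{l:gas}
Suppose that $j\ge1$, that \eqref{e:dom} holds and that $y_*$ is small enough. Then, for all sufficiently large $n$,
$$
Z_j(K;0)\ge\frac12,\qquad\frac{d^2}{dt^2}\Big|_{t=0}Z_j(K;t\chi v)\ge c\,Z_j(K;0).
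$$
\end{lemma}

\begin{proof}
Attach to each defect the three blocks following it, and call the result a tile. Every other block is an empty tile. Configurations without the extra defect then correspond to colored tilings of $\T_n$. At $h=0$, an empty tile carries the $q\times q$ identity matrix. A tile of length $k+3$ carries the matrix $(K(([0,k),a,b),0))_{a,b}$.

These matrices commute with permutations. So they act by scalars $w_k^+$ on the constant vectors and $w_k^-$ on $V$. Put $W^\pm(x):=\sum_kw_k^\pm x^{k+3}$. For complex $|x|\le2$,
$$
W^+(x)=(q-1)yx^4+O(y^2),\qquad W^-(x)=-yx^4+O(y^2).
$$
The sum over tilings of an interval of length $n$ acts by scalars $d_n^\pm$, whose generating functions are $(1-x-W^\pm(x))^{-1}$. By Rouch\'e's theorem each denominator has exactly one zero $x_\pm$ in $|x|\le2$. These zeros are real, and
$$
x_+=1-(q-1)y+O(y^2)<1<x_-=1+y+O(y^2).
$$
Taking residues, we find that $x_+^nd_n^+$ tends to a limit $1+O(y)$, that $x_+^nd_n^-\to0$, and that both sequences are bounded by $C$.

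Now let $h=t\chi v$ with $t$ complex and $|t|\le1$. Only the tiles meeting $[0,2)$ are affected by $h$. Put $\tau:=\int\chi\,d\mu_j\in[1/5,1/2]$. The tilings in which these are two empty tiles contribute
$$
\sum_ae^{t\tau v\cdot v_a}\big(q^{-1}d^+_{n-2}+(1-q^{-1})d^-_{n-2}\big).
$$
Otherwise at most two tiles meet $[0,2)$, and one of them contains a defect. The sum of their absolute weights over all choices with total length $m$ is at most $Cy2^{-m}$. The rest of the circle gives a factor of modulus at most $Cx_+^{m-n}$. The extra defect contributes at most $CyA^{-n}$. Thus, for large $n$ and uniformly in $|t|\le1$,
$$
x_+^nZ_j(K;t\chi v)=\frac1q\sum_ae^{t\tau v\cdot v_a}+O(y).
$$
The main term has value $1$ and second derivative $\tau^2(q-1)/q^2$ at $t=0$. Cauchy's estimate completes the proof.
\end{proof}

Start with $g_0:=\beta$ and with $y_0,K_0$ from Lemma \ref{l:init}. Iterate Lemma \ref{l:est} as long as $g_j\le9/8$ and $y_j\le y_*$. We call the resulting sequence $(g_j,y_j,K_j)$ the \emph{orbit} of $\beta$.

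\begin{prop}\label{p:orbit}
There are $\eps_0$ and $H_0$, depending only on $q$, such that under (A2) some $\beta_*>0$ has an infinite orbit with $\inf_jg_j>0$.
\end{prop}

\begin{proof}
We divide the proof into three steps.

\medskip
(1) \emph{Coordinates.} Put $\Lambda_j:=\sum_{i\ge j}L^{\eps(i-j)}(\lambda_i-\lambda)$. Then $|\Lambda_j|\le c$ and $\lambda_j+L^\eps\Lambda_{j+1}=\lambda+\Lambda_j$. Define
$$
\rho_j:=\frac\lambda\ell\,g_j\,e^{2P_j(K_j,g_j)},\qquad z_j:=y_je^{-g_j\Lambda_j}.
$$
We have $c^{-1}\le z_j/y_j\le c$ and $P_j(K_j,g_j)=O(y_j^2)$. By \eqref{e:S}, $\log g'=\log g+\eps\ell+2\delta+O(y^4)$. So Lemmas \ref{l:est} and \ref{l:sign} give
\begin{equation}\label{e:flow}
\begin{split}
\log\rho_{j+1}&=\log\rho_j+\eps\ell-a_jz_j^2,\\
\log z_{j+1}&=\log z_j+\ell(1-\rho_j)+b_jz_j,
\end{split}
\end{equation}
where $C_0^{-1}\le a_j\le C_0$ and $|b_j|\le C_0$ for a constant $C_0\ge1$ depending only on $q$.

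Fix $z_*\le1/(64C_0)$ so small that $\rho_j\le17/16$ and $z_j\le z_*$ imply $g_j\le9/8$ and $y_j\le y_*$. In this region the next step is defined, and $z_{j+1}\le2Lz_j$. Next choose $\theta\le1/100$, $\eta>0$ and $\eps_0$, in this order, so that
$$
2L\sqrt{6C_0\theta}\le z_*,\qquad8C_0L\eta\le\theta,\qquad\eps_0\ell\le\eta^2/(2C_0).
$$
In the quadrant $\rho,z>0$ consider the disjoint open sets
$$
\OO:=\{\rho>1+4C_0z\},\qquad\DD:=\{\rho<1-\theta,\ z>\eta\}.
$$

A point of $\partial\OO$ with $z_j\le z_*$ is mapped into $\OO$. Indeed, \eqref{e:flow} gives $\rho_{j+1}\ge\rho_j-2C_0z_j^2$ and $z_{j+1}\le z_je^{-3C_0z_j}\le z_j-C_0z_j^2$.

Likewise, a point of $\partial\DD$ with $z_j\le z_*$ is mapped into $\DD$. First, $\rho_{j+1}<\rho_j$ because $z_j\ge\eta$. If $z_j\le\theta/(2C_0)$, then $z_{j+1}>z_j\ge\eta$. Otherwise $z_{j+1}\ge z_j/2>\eta$.

\medskip
(2) \emph{If $z_0\le2\eta$, then $z_j\le z_*$ as long as the orbit avoids $\OO\cup\DD$.} We use induction on $j$. As $2L\eta\le z_*$, we may assume that $j\ge1$ and $z_{j-1},z_j>\eta$. Let $i$ be the smallest index with $z_i,\dots,z_j>\eta$. Then $z_i\le2L\eta$. Avoiding $\OO$ gives $\rho_i\le1+\theta$, and avoiding $\DD$ gives $\rho_j\ge1-\theta$. For $i\le k<j$, the $k$-th step decreases $\log\rho$ by at least $z_k^2/(2C_0)$. Hence
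$$
z_{j-1}^2\le2C_0\log\frac{1+\theta}{1-\theta}\le6C_0\theta,
$$
and so $z_j\le2Lz_{j-1}\le z_*$. In particular $\rho_j\le17/16$, and the orbit can be continued until it enters $\OO\cup\DD$.

\medskip
(3) \emph{Choice of $\beta_*$.} We have $z_0=e^{-\beta(H+\Lambda_0)}$. Define $\beta_-$ by $z_0=2\eta$, and take $H_0$ so large that $0<\beta_-<1/2$. Put $\beta_+:=21/20$. Then $z_0\le2\eta$ on $[\beta_-,\beta_+]$. The orbit of $\beta_-$ starts in $\DD$ and the orbit of $\beta_+$ starts in $\OO$.

Each $(\rho_j,z_j)$ is continuous in $\beta$ where it is defined. This holds because \eqref{e:K'} is a finite sum and the series for $P_j$ converges uniformly.

Suppose that the orbit of some $\beta$ first meets $\OO\cup\DD$ in $\OO$. By (1), it avoids the closure of $\DD$ up to that time. By continuity and (2), all nearby orbits also meet $\OO$ first. The same is true with $\OO$ and $\DD$ interchanged. We obtain two disjoint, non-empty, relatively open subsets of $[\beta_-,\beta_+]$. Choose $\beta_*$ outside their union. Its orbit is infinite and avoids $\OO\cup\DD$.

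Finally, consider a maximal run of indices with $\rho_j<1-\theta$. Along it $z_j\le\eta$, and so $z_{j+1}\ge e^{\theta/2}z_j$. Thus the sum of $z_j^2$ over the run is at most $\eta^2/(1-e^{-\theta})$. The run starts with $\rho_j\ge\min(\rho_0,1/2)$. By \eqref{e:flow}, $\inf_j\rho_j>0$, and hence $\inf_jg_j>0$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{t:main}
For every integer $q\ge3$ there are $\eps_0>0$ and $H_0<\infty$ such that, under (A1)--(A2), the phase transition is continuous. That is, $0<\beta_c<\infty$ and
$$
m(\beta_c)=\lim_{\beta\downarrow\beta_c}m(\beta)=0.
$$
At $\beta_c$ the Gibbs measure is unique. Moreover, at $\beta_c$ there are $c_1,c_2>0$ such that
\begin{equation}\label{e:main}
p(t)\le c_1t^{2/(1+\alpha)}\quad(t>0),\qquad\sum_{0\le x,x'<r}G(x-x')\ge c_2r^{1+\alpha}\quad(r\ge1).
\end{equation}
\end{thm}

\begin{proof}
Take $\beta=\beta_*$ from Proposition \ref{p:orbit}, and let $N=nL^j$. The first $j$ maps $S$ compose to $h\mapsto t_jh(\cdot/L^j)$, where by \eqref{e:S}
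$$
t_j:=\prod_{i<j}\frac{1-\delta_i}L=(\beta/g_j)^{1/2}L^{-j(1+\alpha)/2}\asymp L^{-j(1+\alpha)/2}.
$$
In the original variables, the Gaussian field integrated at step $i$ has covariance $\beta(\Gamma_{i+1}-\Gamma_i)$. Let $\xi$ have covariance $g_j\Gamma$ on $\T_n$. Then $t_j\xi(\cdot/L^j)$ has covariance $\beta(\Gamma-\Gamma_j)$. Lemmas \ref{l:init} and \ref{l:step} now give a number $E_j$ such that, for $f=t_jh(\cdot/L^j)$,
\begin{equation}\label{e:exact}
Q_N^{(j)}(f)=e^{E_jn}Z_j(K_j;h),\qquad Q_N(f)=e^{E_jn}\,\E\,Z_j(K_j;h+\xi).
\end{equation}

There are at most $c^n$ configurations on $\T_n$. We may assume that $y_*$ was chosen so that $\|K_j\|\le1$. By \eqref{e:young},
$$
|Z_j(K_j;h)|\le c^n\exp\big(2\kappa|h|^2_{\T_n}\big).
$$
With \eqref{e:gauss}, this gives $Q_N(tv)\le e^{E_jn}c^n$ for $0\le t\le t_j$. On the other hand, $\Gamma-\Gamma_j$ is positive definite. So Lemma \ref{l:gas} gives, for $j\ge1$ and large $n$,
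$$
Q_N(0)\ge Q^{(j)}_N(0)\ge\tfrac12e^{E_jn}.
$$
Therefore $p(t)\le cL^{-j}$ for $0\le t\le t_j$. Together with the trivial bound $p(t)\le t$, this proves the first inequality in \eqref{e:main} at $\beta_*$. Since $2/(1+\alpha)>1$, we get $p'(0+)=0$. By (P2), $m(\beta_*)=0$ and the Gibbs measure at $\beta_*$ is unique. In particular $\beta_*\le\beta_c$.

Next take $h=t\chi v$ in the first identity in \eqref{e:exact}, and differentiate twice at $t=0$. By (P1), the expectation of $(v\cdot s_x)(v\cdot s_{x'})$ is $(q-1)q^{-2}\phi^{(j)}_N(x\lr x')$. So Lemma \ref{l:gas} gives, for large $n$,
$$
c\le t_j^2\sum_{0\le x,x'<L^j}\phi^{(j)}_N(x\lr x')\le t_j^2\sum_{0\le x,x'<L^j}\phi_N(x\lr x').
$$
Let $n\to\infty$ and use (P2). This proves the second inequality in \eqref{e:main} for $r=L^j$, and hence for all $r$ by monotonicity. It follows that $\sum_xG(x)=\infty$ at $\beta_*$. By (P3), $\beta_*\ge\beta_c$. Thus $\beta_*=\beta_c$, and the limit as $\beta\downarrow\beta_c$ follows from right continuity.
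\end{proof}

The two exponents follow from \eqref{e:main} and correlation inequalities.

\begin{corollary}\label{c:eta}
Under (A1)--(A2), at $\beta=\beta_c$ we have $G(x)\asymp|x|^{\alpha-1}$ for $x\ne0$.
\end{corollary}

\begin{proof}
The two reflections in (P4) give $G(x)^2\le G(x-1)G(x+1)$ for $x\ge1$. A bounded log-convex sequence is non-increasing, so $G$ is non-increasing in $|x|$.

By (P2) and (P4), the spectral measure of $G$ has a density at most $c_1|k|^{-\alpha}$ on $0<|k|\le\pi$. It has no atom at $0$, because $G(x)\to0$. Hence
$$
r^2G(r)\le\sum_{0\le x,x'<r}G(x-x')\le c_2\int_{-\pi}^\pi\min(r^2,k^{-2})|k|^{-\alpha}dk\le c_3r^{1+\alpha}.
$$
This is the upper bound. Combining it with \eqref{e:main}, we get for integers $R\ge r\ge1$
$$
c_4R^\alpha\le\sum_{|x|<R}G(x)\le c_5r^\alpha+2RG(r).
$$
Taking $R$ to be a large fixed multiple of $r$ gives the lower bound.
\end{proof}

\begin{corollary}\label{c:delta}
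Under (A1)--(A2), we have $m(\beta_c,t)\asymp t^{(1-\alpha)/(1+\alpha)}$ for $0<t\le1$.
\end{corollary}

\begin{proof}
Put $\Psi(t):=q^{-1}\sum_ae^{tv\cdot v_a}$. This function is log-convex with $\Psi(0)=1$, so $\Psi(t+t')\ge\Psi(t)\Psi(t')$ for $t,t'\ge0$. Its Taylor coefficients are non-negative, so $\Psi(t)\ge1+ct^2$ for $t\ge0$.

Divide $\Z/N\Z$ into intervals $I$ of length $r$. By (P1),
$$
\frac{Q_N(tv)}{Q_N(0)}=\phi_N\Big[\prod_{\cal C}\Psi(t|{\cal C}|)\Big]\ge\phi_N\Big[\prod_I\prod_{\cal C}\Psi(t|{\cal C}\cap I|)\Big],
$$
where ${\cal C}$ runs over the clusters. For each $I$, the inner product is an increasing function of the bond configuration. It is at least $1+ct^2\sum_{x,x'\in I}1_{\{x\lr x'\}}$. The FKG inequality and \eqref{e:main} give
$$
p(t)\ge r^{-1}\log(1+c_1t^2r^{1+\alpha}).
$$
With $r=\lceil t^{-2/(1+\alpha)}\rceil$ we obtain $p(t)\ge c_2t^{2/(1+\alpha)}$. By convexity, $p(t)/t\le p'(t+)\le p(2t)/t$. The upper bound in \eqref{e:main} completes the proof.
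\end{proof}

\section{Examples}

We finish by combining Theorem \ref{t:main} with the known discontinuity results.

\begin{example}
Fix $q\ge3$ and $H\ge H_0$, and let $\alpha$ vary in (A1). The transition is discontinuous at $\alpha=1$ by \cite{ACCN}, and continuous for $1-\eps_0\le\alpha<1$ by Theorem \ref{t:main}. We check that the magnetization again has a jump when $\alpha$ is small.

Let $\widehat J$ be the Fourier transform of $J$, normalized by $\widehat J(0)=1$, and put
$$
{\cal I}:=\frac1{2\pi}\int_{-\pi}^\pi\frac{\widehat J(k)^2}{1-\widehat J(k)}\,dk .
$$
It is shown in \cite{BCC} that, for reflection positive couplings, $\beta\mapsto m(\beta)$ has a jump whenever ${\cal I}$ is small in terms of $q$. It is also shown there that the value ${\cal I}_0$ of this integral for the pure power law tends to $0$ as $\alpha\to0$. Let $\widehat J_0$ be the normalized transform of the pure power law. Then
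$$
\widehat J(k)=(1-w)\widehat J_0(k)+w\cos k,\qquad w:=H\Big/\Big(H+\sum_{x\ge1}x^{-1-\alpha}\Big),
$$
and $w\to0$ as $\alpha\to0$. We have $1-\widehat J\ge(1-w)(1-\widehat J_0)$, and the mean of $(1-\widehat J_0)^{-1}$ is $1+{\cal I}_0$. Hence
$$
{\cal I}\le\frac{2{\cal I}_0+2w^2(1+{\cal I}_0)}{1-w}\longrightarrow0 .
$$
So, along this one family of couplings, the order of the transition changes at least twice as $\alpha$ runs through $(0,1]$.
\end{example}

\begin{example}
Let $q=3$ and $1-\eps_0\le\alpha<1$. In \cite{BCC}, couplings with decay exponent $1+\alpha$ and a first-order transition are constructed for every $\alpha\in(0,1)$. The couplings (A1) with $H\ge H_0$ have the same decay exponent and a continuous transition. Thus $q$ and $\alpha$ alone do not determine the order of the transition, and Theorem \ref{t:main} requires some hypothesis on the couplings beyond their rate of decay.
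\end{example}

\end{document}
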